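\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,mathtools}
\usepackage[british]{babel}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\N}{\mathbb N}
\newcommand*{\R}{\mathbb R}
\newcommand*{\EZ}{\mathrm E\mathcal Z}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\inpr}[2]{\langle#1,#2\rangle}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}

\title{Equivariant compactifications, stable Jacobi fields and property~A}
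\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a finitely generated group is exact if it has an
  \(\EZ\)-structure in which the translates of compact sets shrink at a
  square-summable rate.  No convexity is assumed.  The same method gives
  exactness for the fundamental groups of complete Riemannian manifolds with
  bounded asymptote and Ricci curvature bounded below; this class contains all
  closed manifolds without focal points.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

There are two standard ways to deduce the Novikov conjecture for a
group~\(G\) from its large scale geometry.  The first uses a contractible
equivariant compactification that is small at infinity
(\cite{CP,Higson,FL}).  The second uses Yu's property~A (\cite{Yu}), which is
equivalent to exactness of~\(G\).  Here we show that a quantitative form of the
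first hypothesis implies the second.

Let~\(G\) be a finitely generated group that acts on a compact absolute
retract~\(Z\) with metric~\(\rho\), and let \(X\subseteq Z\) be a non-empty,
open, invariant subset on which the action is proper and cocompact.  For a
compact subset \(K\subseteq X\), we put
\[
\omega_K(n) \defeq \sup\{\diam_\rho(gK) \mid g\in G,\ \abs{g}\ge n\}.
\]
The definition of an \(\EZ\)-structure asks that \(\omega_K(n)\to0\).  Our first
main result, Theorem~\ref{the:compactification}, says that~\(G\) is exact if
\begin{equation}
  \label{eq:square-summable}
  \sum_{n=0}^\infty \omega_K(n)^2<\infty
  \qquad\text{for all compact }K\subseteq X.
\end{equation}
The action on~\(Z\) itself need not be amenable.  For instance, the product of
a non-Abelian free group with~\(\mathbb Z\) fixes two points of its visual
boundary.

The model case is a group that acts geometrically on a proper CAT(0) space;
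then \(\omega_K(n)=O(1/n)\).  Whether such groups have property~A was a
long-standing question, which was answered very recently
in~\cite{Hadamard}.  Our theorem contains this result, and its proof uses no
geodesics: the only global input is that~\(Z\) has the fixed point property and
is a retract of a convex set.  The closest earlier result of a topological
nature that we know is due to Dranishnikov (\cite{Dranishnikov}).  He shows
that the fundamental group of a closed aspherical manifold with proper
Lipschitz cohomology contains no expander.  But a space without expanders may
still fail to have property~A (\cite{AGS}).

Our second main result concerns Riemannian manifolds without conjugate points.
Such a manifold has \emph{bounded asymptote} if its stable Jacobi fields are
uniformly bounded in forward time (\cite{Eschenburg}).  This holds for
manifolds without focal points and, in particular, for those of non-positive
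curvature.  It allows curvature of both signs and does not require distance
functions to be convex.  We know no way to reduce questions about these
manifolds to CAT(0) spaces: Ivanov and Kapovitch ask in~\cite{IK} whether closed
manifolds without conjugate or without focal points admit non-positively curved
metrics, and a counterexample without conjugate points is constructed
in~\cite{OpenAI}.

We prove that a complete, simply connected manifold with bounded asymptote and
Ricci curvature bounded below has property~A
(Corollary~\ref{cor:asymptote}).  Hence any group that acts properly and
isometrically on it is exact.  No cocompactness is needed, and the stable
Jacobi fields may even grow like~\(t^\beta\) for some \(\beta<1/4\).  The
geometric ingredient is the estimate
\begin{equation}
  \label{eq:linear_growth}
  \abs{J(t)} \ge \mathrm{const}\cdot t\,\abs{J'(0)}
\end{equation}
for Jacobi fields with \(J(0)=0\) on a manifold with bounded asymptote.  The
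classical lower bounds are of order~\(\sqrt t\) (see \cite{EO,Eschenburg}), and
this just fails to suffice for our purposes.

Both results follow from one criterion, Theorem~\ref{the:criterion}.  Suppose
that each finitely supported probability measure on a graph has a centre: either
half of the mass lies near this point, or there is a bounded function of
definite variance whose variation at distance~\(n\) from this point is at most
\(\omega(n)\).  Then the graph has property~A, provided
\(\sum\omega(n)^2<\infty\).  The critical exponent~\(1/2\) is the same as in the
theorem of Guentner and Kaminker on Hilbert space compression (\cite{GK}).
But we are given no embedding, only a single bounded function for each measure.

The idea of the proof is that such a function splits a measure into two parts
with smaller average entropy, at a cost in energy of order \(\omega(n)^2\).  A
measure on a ball of radius~\(n\) has entropy \(O(n)\), so that its radius can
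be halved at a cost of order \(n\omega(n)^2\).  Trading entropy for energy in
this way is in the spirit of Eldan's stochastic localisation (\cite{Eldan}); the
energy is computed by a discrete form of the IMS localisation formula
(see~\cite{Simon}).

Two questions remain open.  We do not know whether~\eqref{eq:square-summable}
can be weakened to \(\omega_K(n)\to0\), and we do not prove exactness for the
fundamental groups of \emph{all} closed manifolds without conjugate points.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Property A and weighted F\o lner sets}
\label{sec:property_A}

Throughout, \(Y\) is a connected graph with vertex degrees at most~\(D\).  We
identify it with its set of vertices, write~\(d\) for the path metric and
\(B(z,R)\) for closed balls.  For \(u\colon Y\to\R\), let
\[
\abs{\nabla u}(y) \defeq \max\{\abs{u(y)-u(y')} \mid y'\text{ adjacent to }y\}.
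\]

The graph~\(Y\) has \emph{property~A} if, for each \(\varepsilon>0\), there are
\(R\in\N\) and probability measures~\(\xi_y\) on \(B(y,R)\) for \(y\in Y\) with
\(\norm{\xi_y-\xi_{y'}}_1\le\varepsilon\) for adjacent \(y,y'\)
(see~\cite{HR}).  Among spaces of bounded geometry, this property is a coarse
invariant and passes to subspaces.  It implies the coarse Baum--Connes
conjecture (\cite{Yu}).  A countable group with a proper left invariant metric
has property~A if and only if it acts amenably on some compact space, if and
only if it is exact (\cite{HR,Ozawa}).  In this case, its Baum--Connes assembly
map is split injective for all coefficients (\cite{Higson}).

A \emph{weight} is a non-zero, finitely supported function~\(w\) from the edges
of~\(Y\) to \([0,\infty)\).  We put
\[
m(y)\defeq\sum_{e\ni y} w(e),
\qquad
H\defeq\{y\in Y\mid m(y)>0\}.
\]
For \(E\subseteq Y\), let \(\partial E\) be the set of edges with exactly one
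end in~\(E\).  The following lemma is a variant of known results on uniform
local amenability (see \cite{BNSWW,Elek}); we include the short proof.

\begin{lemma}
  \label{lem:Folner}
  Suppose that for each \(\varepsilon>0\) there is \(R\in\N\) with the
  following property: for any weight~\(w\), there is a non-empty subset
  \(E\subseteq H\) that lies in a ball of radius~\(R\) and satisfies
  \(w(\partial E)\le\varepsilon\, m(E)\).  Then~\(Y\) has property~A.
\end{lemma}

\begin{proof}
  Let \(A\subseteq Y\) be finite and let~\(w\) be a weight on the edges with
  both ends in~\(A\).  Choose~\(E\) as in the hypothesis, replace~\(w\) by zero
  on all edges that meet~\(E\), and repeat until nothing is left of~\(w\).  The
  chosen sets are disjoint.  Adding singletons, we get a partition of~\(A\) into
  sets of diameter at most~\(2R\).  The edges cut by this partition have total
  weight at most \(\varepsilon\, m(A)=2\varepsilon\sum_e w(e)\).

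  By the minimax theorem, there is a random partition of~\(A\) into sets of
  diameter at most~\(2R\) that cuts each edge in~\(A\) with probability at
  most~\(2\varepsilon\).  Let~\(\xi_y\) be the expectation of the uniform
  distribution on the part containing~\(y\).  It is supported in \(B(y,2R)\),
  and \(\norm{\xi_y-\xi_{y'}}_1\le4\varepsilon\) for adjacent \(y,y'\in A\).
  Now let~\(A\) exhaust~\(Y\) and pass to a diagonal subsequence.
\end{proof}

\subsection{Compactifications that are small at infinity}
\label{sec:compactifications}

Let~\(G\) be a group with a finite symmetric generating set~\(S\) and word
length \(\abs{g}\).  Its Cayley graph has the metric
\(d(z,g)=\abs{z^{-1}g}\).

\begin{definition}
  \label{def:compactification}
  An \emph{AR-compactification} for~\(G\) consists of a compact metrisable
  absolute retract~\(Z\) with an action of~\(G\) by homeomorphisms and a
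  non-empty, open, \(G\)-invariant subset \(X\subseteq Z\), such that~\(G\) acts
  properly and cocompactly on~\(X\) and \(\omega_K(n)\to0\) for all compact
  subsets \(K\subseteq X\).  We call it \emph{square-summable}
  if~\eqref{eq:square-summable} holds for some metric~\(\rho\) that defines the
  topology of~\(Z\).
\end{definition}

The \(\EZ\)-structures of Farrell and Lafont (\cite{FL}), which are the
equivariant form of Bestvina's \(\mathcal Z\)-structures (\cite{Bestvina}), are
AR-compactifications.  We do not need their further requirements that
\(Z\setminus X\) be a \(\mathcal Z\)-set, that~\(Z\) be finite-dimensional, and
that the action on~\(X\) be free.

\begin{example}
  \label{exa:CAT0}
  Let~\(G\) act properly, cocompactly and isometrically on a proper CAT(0)
  space~\(X\), and let~\(Z\) be the visual compactification.  This is an
  absolute retract (see~\cite{DL}).  Fix \(o\in X\) and let
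  \(\pi_k\colon Z\to X\) be the radial projection onto the ball of radius~\(k\)
  around~\(o\).  The topology of~\(Z\) is defined by the metric
  \[
  \rho(x,y)\defeq\sum_{k=1}^\infty 2^{-k}\,d_X(\pi_kx,\pi_ky).
  \]
  If \(x,y\in X\) have distance at least \(t>0\) from~\(o\), then
  \(d_X(\pi_kx,\pi_ky)\le 2k\,d_X(x,y)/t\) by convexity of the metric.  Since
  the orbit map is a quasi-isometry, \(\omega_K(n)=O(1/n)\).
\end{example}

\subsection{Stable Jacobi fields}
\label{sec:stable_Jacobi}

Let~\(X\) be a complete, simply connected Riemannian manifold without conjugate
points, of dimension at least~\(2\).  Its exponential maps are diffeomorphisms.
Let~\(v\) be a unit tangent vector and~\(\gamma_v\) its geodesic.  We only
consider vector fields along~\(\gamma_v\) that are orthogonal to~\(\gamma_v'\).
The \emph{index form} on an interval is
\[
I(V,W)\defeq\int
\bigl(\inpr{V'}{W'}-\inpr{R(V,\gamma_v')\gamma_v'}{W}\bigr)\,\mathrm ds,
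\qquad
I(V)\defeq I(V,V).
\]
If~\(V\) is a Jacobi field, then \(I(V,W)\) is the difference of the values of
\(\inpr{V'}{W}\) at the end points.  Since there are no conjugate points, a
Jacobi field minimises~\(I\) among all piecewise smooth fields with the same
boundary values.

For \(\xi\perp v\) and \(t>0\), let~\(J^\xi_t\) be the Jacobi field with
\(J^\xi_t(0)=\xi\) and \(J^\xi_t(t)=0\), and put
\(U_t(v)\xi\defeq(J^\xi_t)'(0)\).  On the interval \([0,t]\), we have
\begin{equation}
  \label{eq:index_U}
  I(J^\xi_t)=-\inpr{U_t(v)\xi}{\xi}.
\end{equation}
The operators \(U_t(v)\) are symmetric and increase to a limit \(U_\infty(v)\)
for \(t\to\infty\) (\cite{Green}).  The \emph{stable Jacobi
  field}~\(J^\xi_\infty\) has initial value~\(\xi\) and initial derivative
\(U_\infty(v)\xi\).  We measure the speed of convergence by the non-increasing
function
\[
a(t)\defeq\sup_v\,\norm{U_\infty(v)-U_t(v)}\in[0,\infty].
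\]

\begin{definition}
  Let \(\beta\ge0\).  The stable Jacobi fields of~\(X\) have \emph{growth
    exponent~\(\beta\)} if there is a constant~\(b\) with
  \begin{equation}
    \label{eq:growth_exponent}
    \abs{J^\xi_\infty(s)}\le b\,(1+s)^\beta\abs{\xi}
    \qquad\text{for all \(v\), \(\xi\perp v\) and \(s\ge0\).}
  \end{equation}
  If this holds for \(\beta=0\), then~\(X\) and its quotients have
  \emph{bounded asymptote}.
\end{definition}

If~\(X\) has no focal points, then the length of a stable Jacobi field is
non-increasing, so that~\eqref{eq:growth_exponent} holds with \(\beta=0\) and
\(b=1\) (see~\cite{Eschenburg}).

\section{F\o lner sets from functions of vanishing variation}
\label{sec:criterion}

In this section, we prove the criterion on which both applications rest.

\begin{definition}
  \label{def:centres}
  Let \(\omega\colon\N\to[0,2]\) be non-increasing.  The graph~\(Y\) has
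  \emph{centres with decay~\(\omega\)} if there are \(c>0\) and \(R_0\in\N\)
  such that, for each finitely supported probability measure~\(\mu\) on~\(Y\),
  there is \(z\in Y\) with one of the following properties:
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item \(\mu\bigl(B(z,R_0)\bigr)\ge1/2\);
  \item there is \(u\colon Y\to[-1,1]\) with \(\Var_\mu(u)\ge c\) and
    \(\abs{\nabla u}(y)\le\omega\bigl(d(z,y)\bigr)\) for all \(y\in Y\).
  \end{enumerate}
\end{definition}

Fix a weight~\(w\), and let \(m\) and~\(H\) be as in
\S\ref{sec:property_A}.  A \emph{state} is a function
\(\varphi\colon Y\to[0,\infty)\) that is supported in~\(H\) and for which
\(\mu_\varphi\defeq m\varphi^2\) is a probability measure.  Its \emph{energy}
and \emph{entropy} are
\[
Q(\varphi)\defeq\sum_{e=\{y,y'\}} w(e)\bigl(\varphi(y)-\varphi(y')\bigr)^2,
\qquad
\Ent(\varphi)\defeq-\sum_y\mu_\varphi(y)\log\mu_\varphi(y).
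\]
Both are non-negative.  Let \(\lambda(R)\) be the least energy of a state that
is supported in some ball of radius~\(R\).  Since~\(H\) is finite and a function
that is constant on~\(H\) has energy zero, \(\lambda(R)=0\) for large~\(R\).

A function \(\theta\colon Y\to[0,\pi/2]\) splits a state~\(\varphi\) into two.
We put
\[
\chi_1\defeq\cos\theta,\qquad
\chi_2\defeq\sin\theta,\qquad
p_i\defeq\sum_y\chi_i(y)^2\mu_\varphi(y),\qquad
\varphi_i\defeq\chi_i\varphi/\sqrt{p_i}.
\]
Then \(p_1+p_2=1\).  Terms with \(p_i=0\) are omitted in the following.

\begin{lemma}
  \label{lem:splitting}
  With \(\mu\defeq\mu_\varphi\), we have
  \begin{align}
    \label{eq:split_energy}
    \sum_i p_i\,Q(\varphi_i)
    &\le Q(\varphi)+\frac12\sum_y\mu(y)\abs{\nabla\theta}(y)^2,\\
    \label{eq:split_entropy}
    \sum_i p_i\Ent(\varphi_i)
    &\le\Ent(\varphi)-2\Var_\mu(\cos^2\theta).
  \end{align}
\end{lemma}

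\begin{proof}
  For an edge \(\{y,y'\}\), the relation \(\chi_1^2+\chi_2^2=1\) gives
  \begin{multline*}
    \sum_i\bigl(\chi_i(y)\varphi(y)-\chi_i(y')\varphi(y')\bigr)^2\\
    =\bigl(\varphi(y)-\varphi(y')\bigr)^2
    +\varphi(y)\varphi(y')\sum_i\bigl(\chi_i(y)-\chi_i(y')\bigr)^2.
  \end{multline*}
  The last term is at most
  \(\frac12\bigl(\varphi(y)^2+\varphi(y')^2\bigr)
  \bigl(\theta(y)-\theta(y')\bigr)^2\).  Multiplying by the weight of the edge
  and summing, we get~\eqref{eq:split_energy}.

  Since \(\mu_{\varphi_i}=\chi_i^2\mu/p_i\), we have
  \[
  \Ent(\varphi)-\sum_ip_i\Ent(\varphi_i)
  =\sum_y\mu(y)\sum_i\chi_i(y)^2\log\frac{\chi_i(y)^2}{p_i}.
  \]
  The inner sum is at least \(2\bigl(\chi_1(y)^2-p_1\bigr)^2\) by Pinsker's
  inequality, and~\(p_1\) is the mean of~\(\chi_1^2\).  This
  proves~\eqref{eq:split_entropy}.
\end{proof}

The next lemma bounds the cost of halving the radius of a state.

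\begin{lemma}
  \label{lem:halving}
  Let~\(Y\) have centres with decay~\(\omega\).  There is a constant~\(C\) that
  depends only on \(c\) and~\(D\) such that
  \[
  \lambda(2r)\le\lambda(4r)+C\bigl(r\,\omega(r)^2+r^{-1/2}\bigr)
  \]
  for all weights and all integers \(r\ge\max\{R_0,3\}\).
\end{lemma}

\begin{proof}
  Let~\(A\) be a ball of radius~\(4r\) that supports a state of energy
  \(\lambda(4r)\).  Put
  \[
  \eta\defeq\frac2c\bigl(\omega(r)^2+8r^{-3/2}\bigr),
  \qquad
  F\defeq Q+\eta\Ent.
  \]
  The states supported in~\(A\) form a compact set.  Let~\(\varphi\)
  minimise~\(F\) on this set, and write \(F_0\defeq F(\varphi)\) and
  \(\mu\defeq\mu_\varphi\).  The ball~\(A\) has at most \((D+1)^{4r}\) points.
  Hence
  \[
  F_0\le\lambda(4r)+4r\eta\log(D+1).
  \]
  Therefore, it suffices to prove \(\lambda(2r)<F_0+r^{-1/2}\).  We assume the
  contrary,
  \begin{equation}
    \label{eq:contrary}
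    \lambda(2r)\ge F_0+r^{-1/2}.
  \end{equation}
  For any splitting of~\(\varphi\), the states~\(\varphi_i\) are supported
  in~\(A\), so that \(F(\varphi_i)\ge F_0\).  Lemma~\ref{lem:splitting} yields
  \begin{equation}
    \label{eq:minimality}
    \sum_ip_i\bigl(F(\varphi_i)-F_0\bigr)+2\eta\Var_\mu(\cos^2\theta)
    \le\frac12\sum_y\mu(y)\abs{\nabla\theta}(y)^2,
  \end{equation}
  where all terms on the left are non-negative.

  First we show that balls of radius~\(r\) have little mass.  Let \(z\in Y\) be
  arbitrary.  Let \(\theta(y)\) be~\(0\) for \(d(z,y)\le r\), be~\(\pi/2\) for
  \(d(z,y)\ge2r\), and be an affine function of \(d(z,y)\) in between.  Then the
  right hand side of~\eqref{eq:minimality} is at most
  \(\pi^2/(8r^2)\le2r^{-2}\).  The state~\(\varphi_1\) is supported in
  \(B(z,2r)\), so that \(F(\varphi_1)\ge\lambda(2r)\ge F_0+r^{-1/2}\)
  by~\eqref{eq:contrary}.  Hence
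  \begin{equation}
    \label{eq:little_mass}
    \mu\bigl(B(z,r)\bigr)\le p_1\le2r^{-3/2}<1/2
    \qquad\text{for all }z\in Y.
  \end{equation}

  Since \(r\ge R_0\), this excludes case~(a) of Definition~\ref{def:centres}.
  Choose \(z\) and~\(u\) as in case~(b), and split~\(\varphi\) by
  \(\theta\defeq\pi/4+u/2\).  Then \(\cos^2\theta=(1-\sin u)/2\).  The
  derivative of the sine function on \([-1,1]\) is at least~\(1/2\).  Writing
  the variance as half the mean square difference of two independent samples,
  we find \(\Var_\mu(\cos^2\theta)\ge c/16\).  Moreover,
  \(\abs{\nabla u}\le\omega(r)\) outside \(B(z,r)\) and \(\abs{\nabla u}\le2\)
  everywhere.  Now \eqref{eq:minimality} and~\eqref{eq:little_mass} give
  \[
  \frac{\eta c}{8}
  \le\frac18\sum_y\mu(y)\abs{\nabla u}(y)^2
  \le\frac18\bigl(\omega(r)^2+8r^{-3/2}\bigr)
  =\frac{\eta c}{16}.
  \]
  This is impossible because \(\eta>0\).
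\end{proof}

\begin{theorem}
  \label{the:criterion}
  Let~\(Y\) be a connected graph of bounded degree that has centres with
  decay~\(\omega\).  If \(\sum_n\omega(n)^2<\infty\), then~\(Y\) has
  property~A.
\end{theorem}

\begin{proof}
  Let \(2^k\ge\max\{R_0,3\}\).  We add the inequalities of
  Lemma~\ref{lem:halving} for \(r=2^j\), \(j\ge k\).  Since~\(\lambda\)
  eventually vanishes, we get
  \[
  \lambda(2^{k+1})\le\delta_k
  \defeq C\sum_{j\ge k}\bigl(2^j\omega(2^j)^2+2^{-j/2}\bigr).
  \]
  The numbers~\(\delta_k\) do not depend on the weight, and \(\delta_k\to0\) by
  Cauchy's condensation test.

  Thus any weight admits a state~\(\varphi\) that is supported in a ball of
  radius~\(2^{k+1}\) and has \(Q(\varphi)\le\delta_k\).  Let
  \(E_t\defeq\{y\mid\varphi(y)^2>t\}\).  Then
  \(\int_0^\infty m(E_t)\,\mathrm dt=1\), and the Cauchy--Schwarz inequality
  gives
  \[
  \int_0^\infty w(\partial E_t)\,\mathrm dt
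  =\sum_{e=\{y,y'\}}w(e)\abs{\varphi(y)^2-\varphi(y')^2}
  \le\sqrt{2Q(\varphi)}\le\sqrt{2\delta_k}.
  \]
  Hence some non-empty~\(E_t\) satisfies
  \(w(\partial E_t)\le\sqrt{2\delta_k}\,m(E_t)\), and Lemma~\ref{lem:Folner}
  applies.
\end{proof}

\section{Exactness and equivariant compactifications}
\label{sec:exact_compactification}

Let \(X\subseteq Z\) be an AR-compactification for~\(G\), and let~\(\rho\) be a
metric on~\(Z\), scaled to have diameter at most~\(1\).  We are going to find
centres by a fixed point argument.

Let~\(P\) be the compact convex set of probability measures on~\(Z\).  Its
weak\(^*\) topology is defined by the Kantorovich metric
\[
W(\alpha,\alpha')\defeq
\sup\Bigl\{\int f\,\mathrm d\alpha-\int f\,\mathrm d\alpha'
\Bigm| f\colon Z\to\R\text{ is \(1\)-Lipschitz}\Bigr\},
\]
which comes from a norm.  We identify points of~\(Z\) with Dirac measures.  Then
\(Z\subseteq P\) is closed and
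\(W(\alpha,\xi)=\int\rho(\zeta,\xi)\,\mathrm d\alpha(\zeta)\) for \(\xi\in Z\).
The action of~\(G\) extends to~\(P\).  Since~\(Z\) is an absolute retract, there
is a continuous retraction \(q\colon P\to Z\), which need not be equivariant.
By Schauder's theorem, any continuous map \(Z\to Z\) has a fixed point.

We fix \(x_0\in X\).  For a probability measure~\(\mu\) on~\(G\), we write
\(\bar\mu\in P\) for its image under \(g\mapsto gx_0\).

\begin{proposition}
  \label{pro:fixed_point}
  There are \(\delta>0\) and \(R_0\in\N\) with the following property.  If a
  finitely supported probability measure~\(\mu\) on~\(G\) satisfies
  \(W(z^{-1}\bar\mu,Z)<\delta\) for all \(z\in G\), then
  \(\mu\bigl(B(z,R_0)\bigr)\ge1/2\) for some \(z\in G\).
\end{proposition}

\begin{proof}
  First we choose the constants.  Let \(K\subseteq X\) be compact with
  \(GK=X\).  Let \(\psi\colon Z\to[0,1]\) be continuous with \(\psi|_K=1\) and
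  with compact support \(L\subseteq X\).  The set
  \(\Sigma\defeq\{g\in G\mid gL\cap L\ne\emptyset\}\) is finite and symmetric;
  let~\(N\) be its cardinality.  Since~\(P\) is compact, there is a
  non-decreasing function \(\sigma\colon(0,\infty)\to(0,\infty)\) with
  \(\sigma(t)\ge t\) and \(\lim_{t\to0}\sigma(t)=0\) such that
  \begin{align}
    \label{eq:modulus_action}
    W(\alpha,\alpha')\le t
    &\implies W(g\alpha,g\alpha')\le\sigma(t)\quad\text{for all }g\in\Sigma,\\
    \label{eq:modulus_retraction}
    W(\alpha,Z)\le t
    &\implies W\bigl(q(\alpha),\alpha\bigr)\le\sigma(t).
  \end{align}
  Put \(\tau(t)\defeq\sigma\bigl(2\sigma(\sigma(t))\bigr)\).  Choose
  \(\varepsilon>0\) such that the closed \(2\varepsilon\)-neighbourhood~\(K'\)
  of~\(K\) in~\(Z\) lies in~\(X\).  By properness, there is~\(R_0\) with
  \(\abs{g}\le R_0\) whenever \(gx_0\in K'\).  Finally, choose \(\delta>0\) with
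  \(\tau^N(\sigma(\delta))\le\varepsilon\), where~\(\tau^N\) is the \(N\)th
  iterate.

  Now let~\(\mu\) be as in the statement.  We call \(\xi\in Z\)
  \emph{\(t\)-good for \(z\in G\)} if \(W(z^{-1}\xi,z^{-1}\bar\mu)\le t\).  The
  set \(\{x_0\}\cup\supp\bar\mu\) is a compact subset of~\(X\), so that the
  diameters of its translates tend to zero.  Hence~\(x_0\) is \(\delta\)-good
  for all but finitely many elements of~\(G\).  Let \(z_1,\dotsc,z_k\) be the
  exceptions.  We define continuous maps \(M_i\colon Z\to Z\) by
  \(M_0(x)\defeq x_0\) and
  \[
  M_i(x)\defeq z_i\cdot q\Bigl(
  \bigl(1-\psi(z_i^{-1}x)\bigr)\,z_i^{-1}M_{i-1}(x)
  +\psi(z_i^{-1}x)\,z_i^{-1}\bar\mu\Bigr),
  \]
  where the convex combination is formed in~\(P\).  Notice that
  \(M_i(x)=M_{i-1}(x)\) unless \(x\in z_iL\).

  Let~\(x\) be a fixed point of~\(M_k\).  Since~\(M_k\) maps \(Z\setminus X\)
  to \(x_0\in X\), we have \(x\in X\).  Choose \(z\in G\) with \(x\in zK\).  We
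  claim that \(x=M_k(x)\) is \(\varepsilon\)-good for~\(z\).

  There is \(j\in\{0,\dotsc,k\}\) for which \(M_j(x)\) is
  \(\sigma(\delta)\)-good for~\(z\).  If~\(z\) is not one of the exceptions, we
  take \(j=0\).  If \(z=z_j\), then \(\psi(z^{-1}x)=1\) and hence
  \(z^{-1}M_j(x)=q(z^{-1}\bar\mu)\); now use~\eqref{eq:modulus_retraction} and
  the hypothesis on~\(\mu\).

  Suppose next that \(M_{i-1}(x)\) is \(t\)-good for~\(z\) and that
  \(x\in z_iL\).  Then \(z_i^{-1}z\in\Sigma\), and \(M_{i-1}(x)\) is
  \(\sigma(t)\)-good for~\(z_i\) by~\eqref{eq:modulus_action}.  Hence the convex
  combination~\(\alpha\) in the definition of \(M_i(x)\) has distance at
  most~\(\sigma(t)\) both from \(z_i^{-1}M_{i-1}(x)\in Z\) and from
  \(z_i^{-1}\bar\mu\).  By~\eqref{eq:modulus_retraction},
  \[
  W\bigl(q(\alpha),z_i^{-1}\bar\mu\bigr)
  \le\sigma(\sigma(t))+\sigma(t)\le2\sigma(\sigma(t)).
  \]
  Thus \(M_i(x)\) is \(2\sigma(\sigma(t))\)-good for~\(z_i\), and therefore
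  \(\tau(t)\)-good for~\(z\).  There are at most~\(N\) indices~\(i\) with
  \(x\in z_iL\), and the others do not change the point.  Hence \(M_k(x)\) is
  \(\tau^N(\sigma(\delta))\)-good for~\(z\), which proves the claim.

  The claim means that
  \(\sum_g\mu(g)\,\rho(z^{-1}gx_0,z^{-1}x)\le\varepsilon\).  Since
  \(z^{-1}x\in K\), Markov's inequality shows that the elements~\(g\) with
  \(z^{-1}gx_0\in K'\) have mass at least~\(1/2\).  They all belong to
  \(B(z,R_0)\).
\end{proof}

\begin{theorem}
  \label{the:compactification}
  A finitely generated group with a square-summable AR-compactification has
  property~A and hence is exact.  In particular, this holds for any group with
  an \(\EZ\)-structure that satisfies~\eqref{eq:square-summable}.
\end{theorem}

\begin{proof}
  We use a metric~\(\rho\) for which~\eqref{eq:square-summable} holds.  Let
  \(K_0\defeq\{x_0\}\cup Sx_0\).  By Theorem~\ref{the:criterion}, it suffices to
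  show that the Cayley graph of~\(G\) has centres with decay~\(\omega_{K_0}\).

  Let \(\delta\) and~\(R_0\) be as in Proposition~\ref{pro:fixed_point}.  Choose
  points \(\xi_1,\dotsc,\xi_l\) such that each point of~\(Z\) has distance at
  most \(\delta/4\) from one of them, and let \(f_i(\zeta)\defeq\rho(\zeta,\xi_i)\).
  Then
  \begin{equation}
    \label{eq:net}
    \rho(\zeta,\zeta')\le\delta/2+\sum_{i=1}^l\abs{f_i(\zeta)-f_i(\zeta')}
    \qquad\text{for all }\zeta,\zeta'\in Z.
  \end{equation}

  Let~\(\mu\) be a finitely supported probability measure on~\(G\) that gives
  mass less than~\(1/2\) to all balls of radius~\(R_0\).  By
  Proposition~\ref{pro:fixed_point}, there is \(z\in G\) such that
  \(\nu\defeq z^{-1}\bar\mu\) satisfies \(W(\nu,\xi)\ge\delta\) for all
  \(\xi\in Z\).  Hence \(\iint\rho\,\mathrm d\nu\,\mathrm d\nu\ge\delta\).
  By~\eqref{eq:net}, there is~\(i\) with
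  \[
  \iint\abs{f_i(\zeta)-f_i(\zeta')}\,\mathrm d\nu(\zeta)\,\mathrm d\nu(\zeta')
  \ge\frac{\delta}{2l}.
  \]
  The function \(u(g)\defeq f_i(z^{-1}gx_0)\) takes values in \([0,1]\), and
  \(\Var_\mu(u)\ge\delta^2/(8l^2)\) by the Cauchy--Schwarz inequality.  This
  bound does not depend on~\(\mu\).  Finally, for \(s\in S\),
  \[
  \abs{u(g)-u(gs)}\le\diam_\rho(z^{-1}gK_0)
  \le\omega_{K_0}\bigl(d(z,g)\bigr).\qedhere
  \]
\end{proof}

Together with Example~\ref{exa:CAT0}, this gives another proof of the result
of~\cite{Hadamard} that CAT(0) groups are exact.

\section{Manifolds without conjugate points}
\label{sec:no_conjugate}

We return to the situation of \S\ref{sec:stable_Jacobi}.  Here no group action
is needed, and the centres come from a centre of mass.  The main work is to
control the variation of the direction in which a far away point is seen.

\subsection{Growth of Jacobi fields}
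\label{sec:Jacobi_growth}

\begin{lemma}
  \label{lem:Green_rate}
  If~\eqref{eq:growth_exponent} holds, then \(a(t)\le b^2(1+t)^{2\beta}/t\) for
  all \(t>0\).
\end{lemma}

\begin{proof}
  Let \(J\defeq J^\xi_\infty\) and \(f(s)\defeq1-s/t\).  By the Jacobi equation,
  the integrand of \(I(fJ)\) is \((f')^2\abs{J}^2+(f^2\inpr{J'}{J})'\).  Hence,
  on \([0,t]\),
  \[
  I(fJ)=-\inpr{U_\infty(v)\xi}{\xi}
  +\frac1{t^2}\int_0^t\abs{J(s)}^2\,\mathrm ds.
  \]
  The fields \(fJ\) and~\(J^\xi_t\) have the same boundary values, so that
  \(I(J^\xi_t)\le I(fJ)\).  Using~\eqref{eq:index_U}, we get
  \[
  0\le\inpr{(U_\infty(v)-U_t(v))\xi}{\xi}
  \le\frac1{t^2}\int_0^t\abs{J(s)}^2\,\mathrm ds
  \le\frac{b^2(1+t)^{2\beta}}{t}\abs{\xi}^2.\qedhere
  \]
\end{proof}

\begin{proposition}
  \label{pro:Jacobi}
  Let~\(J\) be a non-zero Jacobi field along~\(\gamma_v\), orthogonal
  to~\(\gamma_v'\), with \(J(0)=0\).  Then
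  \[
  \abs{J'(0)}\le a(t/2)\,\abs{J(t)}\qquad\text{for all }t>0.
  \]
  In particular, if~\(X\) has bounded asymptote with constant~\(b\), then
  \(\abs{J(t)}\ge t\abs{J'(0)}/(2b^2)\).
\end{proposition}

\begin{proof}
  Let \(\zeta\defeq J(t)\), which is non-zero, and let
  \(\bar v\defeq-\gamma_v'(t)\).  Let \(\xi\perp v\).  The Jacobi field
  \(V_0\defeq J^\xi_t+J\) on \([0,t]\) has boundary values \(\xi\)
  and~\(\zeta\).  We apply~\eqref{eq:index_U} to~\(J^\xi_t\) and, on the
  reversed geodesic, to~\(J\).  Since \(I(J,J^\xi_t)=-\inpr{J'(0)}{\xi}\), this
  gives
  \[
  I(V_0)=-\inpr{U_t(v)\xi}{\xi}-\inpr{U_t(\bar v)\zeta}{\zeta}
  -2\inpr{J'(0)}{\xi}.
  \]
  Let~\(V_1\) be the field with the same boundary values that vanishes
  at~\(t/2\) and is a Jacobi field on both halves of the interval.  Then
  \[
  I(V_1)=-\inpr{U_{t/2}(v)\xi}{\xi}-\inpr{U_{t/2}(\bar v)\zeta}{\zeta}.
  \]
  We have \(I(V_0)\le I(V_1)\) and \(U_t-U_{t/2}\le U_\infty-U_{t/2}\).  Hence
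  \[
  -2\inpr{J'(0)}{\xi}\le a(t/2)\bigl(\abs{\xi}^2+\abs{\zeta}^2\bigr).
  \]
  The first assertion follows by taking
  \(\xi=-\abs{\zeta}J'(0)/\abs{J'(0)}\).  The second one follows from the first
  and Lemma~\ref{lem:Green_rate}.
\end{proof}

This proves~\eqref{eq:linear_growth}.  No bound on the curvature was used.

\subsection{Property A}
\label{sec:manifold_A}

\begin{theorem}
  \label{the:manifold}
  Let~\(X\) be a complete, simply connected Riemannian manifold without
  conjugate points whose Ricci curvature is bounded below.  If
  \(\int_{t_0}^\infty a(t)^2\,\mathrm dt<\infty\) for some \(t_0>0\), then~\(X\)
  has property~A.
\end{theorem}

\begin{proof}
  Let \(Y\subseteq X\) be a maximal \(1\)-separated subset, and join two of its
  points by an edge if their distance in~\(X\) is at most~\(3\).  This graph is
  connected, and it has bounded degree by the Bishop--Gromov inequality.  Its
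  metric satisfies \(d_X/3\le d\le d_X+1\), so that it is coarsely equivalent
  to~\(X\).  Define
  \[
  \omega(k)\defeq
  \begin{cases}
    2&\text{for }k\le5,\\
    \min\bigl\{2,\,3a\bigl((k-5)/2\bigr)\bigr\}&\text{for }k\ge6.
  \end{cases}
  \]
  This sequence is non-increasing and square-summable.  We show that~\(Y\) has
  centres with decay~\(\omega\), with \(R_0=1\) and \(c=1/(2\dim X)\).

  Let~\(\mu\) be a finitely supported probability measure on~\(Y\).  Put
  \(h(t)\defeq t^2/2\) for \(t\le1\) and \(h(t)\defeq t-1/2\) for \(t\ge1\).
  Since~\(d_X^2\) is smooth, the function
  \[
  X\to\R,\qquad p\mapsto\sum_y\mu(y)\,h\bigl(d_X(p,y)\bigr),
  \]
  is continuously differentiable.  It is proper and non-negative, and so attains
  its minimum at some point~\(p\).  Let
  \[
  \Theta\colon X\to T_pX,\qquad
  \Theta(y)\defeq\frac{\exp_p^{-1}(y)}{\max\{1,d_X(p,y)\}}.
  \]
  The gradient of our function at~\(p\) is \(-\sum_y\mu(y)\Theta(y)\).
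  Hence~\(\Theta\) has mean zero.  Choose \(z\in Y\) with \(d_X(p,z)\le1\).

  Suppose that \(\mu\bigl(B(z,1)\bigr)<1/2\).  Any \(y\in Y\setminus B(z,1)\)
  has \(d_X(p,y)>1\) and hence \(\abs{\Theta(y)}=1\).  Thus
  \(\sum_y\mu(y)\abs{\Theta(y)}^2\ge1/2\).  Therefore, one of the coordinates
  \(u\colon Y\to[-1,1]\) of~\(\Theta\) in an orthonormal basis of~\(T_pX\) has
  \(\Var_\mu(u)\ge c\).

  It remains to estimate \(\abs{\nabla u}\).  At a point at distance \(t>1\)
  from~\(p\), the derivative of~\(\Theta\) annihilates the radial direction.  On
  the orthogonal complement, it maps \(J(t)\) to \(J'(0)\), where~\(J\) is a
  Jacobi field along the geodesic from~\(p\) with \(J(0)=0\).  Hence its norm is
  at most \(a(t/2)\) by Proposition~\ref{pro:Jacobi}.  Let \(y,y'\in Y\) be
  adjacent and let \(k\defeq d(z,y)\).  There is nothing to prove for
  \(k\le5\).  For \(k\ge6\), we use \(d_X(p,y)\ge k-2\).  The geodesic segment
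  from~\(y\) to~\(y'\) has length at most~\(3\), so that its interior stays at
  distance greater than \(k-5\) from~\(p\).  This gives
  \(\abs{u(y)-u(y')}\le\omega(k)\), and Theorem~\ref{the:criterion} finishes the
  proof.
\end{proof}

\begin{corollary}
  \label{cor:asymptote}
  Let~\(X\) be a complete, simply connected Riemannian manifold without
  conjugate points whose Ricci curvature is bounded below.  Suppose that~\(X\)
  has bounded asymptote or, more generally, that its stable Jacobi fields have
  growth exponent \(\beta<1/4\).  Then
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item \(X\) has property~A and satisfies the coarse Baum--Connes conjecture;
  \item any countable group that acts properly and isometrically on~\(X\) is
    exact, and its Baum--Connes assembly map is split injective for all
    coefficients.
  \end{enumerate}
  In particular, the fundamental group of a closed manifold without focal points
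  is exact.
\end{corollary}

\begin{proof}
  Lemma~\ref{lem:Green_rate} gives \(a(t)^2=O(t^{4\beta-2})\), which is
  integrable at infinity for \(\beta<1/4\).  Hence~\(X\) has property~A by
  Theorem~\ref{the:manifold}.  An orbit map of a proper isometric action is a
  coarse embedding, so that the acting group has property~A as well.  The
  remaining assertions follow from the results quoted in
  \S\ref{sec:property_A}.
\end{proof}

The hypothesis of Theorem~\ref{the:manifold} forces \(U_t\) to converge
uniformly, and hence forces \(U_\infty(v)\) to depend continuously on~\(v\).
This fails for the closed surface without conjugate points constructed
in~\cite{BBB}, although its fundamental group is of course exact.  Thus a proof
for all closed manifolds without conjugate points requires a further idea.

\begin{thebibliography}{99}

\bibitem{AGS}
G.~Arzhantseva, E.~Guentner, and J.~\v Spakula,
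\emph{Coarse non-amenability and coarse embeddings},
Geom. Funct. Anal. \textbf{22} (2012), 22--36.

\bibitem{BBB}
W.~Ballmann, M.~Brin, and K.~Burns,
\emph{On surfaces with no conjugate points},
J. Differential Geom. \textbf{25} (1987), 249--273.

\bibitem{Bestvina}
M.~Bestvina,
\emph{Local homology properties of boundaries of groups},
Michigan Math. J. \textbf{43} (1996), 123--139.

\bibitem{BNSWW}
J.~Brodzki, G.~A. Niblo, J.~\v Spakula, R.~Willett, and N.~Wright,
\emph{Uniform local amenability},
J. Noncommut. Geom. \textbf{7} (2013), 583--603.

\bibitem{CP}
G.~Carlsson and E.~K. Pedersen,
\emph{Controlled algebra and the Novikov conjectures for \(K\)- and
  \(L\)-theory},
Topology \textbf{34} (1995), 731--758.

\bibitem{DL}
D.~Descombes and U.~Lang,
\emph{Convex geodesic bicombings and hyperbolicity},
Geom. Dedicata \textbf{177} (2015), 367--384.

\bibitem{Dranishnikov}
A.~N. Dranishnikov,
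\emph{Lipschitz cohomology, Novikov's conjecture, and expanders},
Proc. Steklov Inst. Math. \textbf{247} (2004), 50--63.

\bibitem{Eldan}
R.~Eldan,
\emph{Thin shell implies spectral gap up to polylog via a stochastic
  localization scheme},
Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Elek}
G.~Elek,
\emph{Uniform local amenability implies property~A},
Proc. Amer. Math. Soc. \textbf{149} (2021), 2573--2577.

\bibitem{Eschenburg}
J.-H. Eschenburg,
\emph{Horospheres and the stable part of the geodesic flow},
Math. Z. \textbf{153} (1977), 237--251.

\bibitem{EO}
J.-H. Eschenburg and J.~J. O'Sullivan,
\emph{Growth of Jacobi fields and divergence of geodesics},
Math. Z. \textbf{150} (1976), 221--237.

\bibitem{FL}
F.~T. Farrell and J.-F. Lafont,
\emph{EZ-structures and topological applications},
Comment. Math. Helv. \textbf{80} (2005), 103--121.

\bibitem{Green}
L.~W. Green,
\emph{A theorem of E.~Hopf},
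Michigan Math. J. \textbf{5} (1958), 31--34.

\bibitem{GK}
E.~Guentner and J.~Kaminker,
\emph{Exactness and uniform embeddability of discrete groups},
J. London Math. Soc. (2) \textbf{70} (2004), 703--718.

\bibitem{Higson}
N.~Higson,
\emph{Bivariant \(K\)-theory and the Novikov conjecture},
Geom. Funct. Anal. \textbf{10} (2000), 563--581.

\bibitem{HR}
N.~Higson and J.~Roe,
\emph{Amenable group actions and the Novikov conjecture},
J. Reine Angew. Math. \textbf{519} (2000), 143--153.

\bibitem{IK}
S.~Ivanov and V.~Kapovitch,
\emph{Manifolds without conjugate points and their fundamental groups},
J. Differential Geom. \textbf{96} (2014), 223--240.

\bibitem{Hadamard}
\emph{Linear isoperimetric inequalities in cocompact Hadamard spaces},
preprint (2026), arXiv:2612.22848.

\bibitem{OpenAI}
OpenAI,
\emph{A three-manifold without conjugate points and without a nonpositively
  curved metric},
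preprint (2026), available at \texttt{github.com/openai/math}.

\bibitem{Ozawa}
N.~Ozawa,
\emph{Amenable actions and exactness for discrete groups},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 691--695.

\bibitem{Simon}
B.~Simon,
\emph{Semiclassical analysis of low lying eigenvalues.~I},
Ann. Inst. H. Poincar\'e Sect. A \textbf{38} (1983), 295--308.

\bibitem{Yu}
G.~Yu,
\emph{The coarse Baum--Connes conjecture for spaces which admit a uniform
  embedding into Hilbert space},
Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}
\end{document}
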